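# Steady inviscid bubbles and drops exist for all Weber numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meyer, Niebel and Seis constructed steady non-spherical bubbles and drops when the Weber number We is close to the vortex Weber number γ. We remove this restriction: non-spherical solutions exist for every (We, γ) ≠ (0,0), and there are infinitely many whenever We > 0. We also continue their two one-phase branches globally. The drop branch reaches every γ. Along the bubble branch the Weber number and the curvature stay bounded while the distance between the poles tends to zero.

## 1. Introduction

### 1.1 The problem

Consider a bubble or drop $\Omega\subset\mathbb R^3$ that translates along the $z$-axis with speed $V$ and solves the two-phase Euler equations with surface tension $\sigma$. The outer flow is irrotational and the inner vorticity is $\frac{15}2Ar\,e_\varphi$, with $A$ constant. With $R_\Omega=(3|\Omega|/4\pi)^{1/3}$, the parameters are
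$$\mathrm{We}=\rho^{\rm out}V^2R_\Omega/\sigma,\qquad \gamma=\rho^{\rm in}A^2R_\Omega^5/\sigma .$$

As in [7, 8], we identify axisymmetric sets and functions with $O(4)$-invariant ones in $\mathbb R^5=\mathbb R^4\times\mathbb R$. Thus $\Delta=\partial_r^2+3r^{-1}\partial_r+\partial_z^2$. The volume and the mean curvature $H$ always refer to $\mathbb R^3$, with $H=2$ on the unit sphere. Put $S=\partial\Omega$ and define $v,w$ by
$$-\Delta v=1\ \text{in }\Omega,\qquad \Delta w=0\ \text{outside }\overline\Omega,\qquad v=w=0\ \text{on }S,\qquad w(\infty)=1 .$$
The stream functions of [1, §2] are $\psi^{\rm in}=\frac{15}2rv\,e_\varphi$ and $\psi^{\rm out}=\frac12r(1-w)e_\varphi$. The free boundary problem of [1] therefore reads, at any length scale,
$$H=\lambda+a\,r^2|\nabla w|^2-b\,r^2|\nabla v|^2\quad\text{on }S,\tag{1}$$
where $\lambda$ is an unknown constant and
$$\mathrm{We}=8aR_\Omega,\qquad \gamma=\tfrac8{225}\,bR_\Omega^5.\tag{2}$$

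A *solution* is a bounded axisymmetric domain satisfying (1), symmetric under $z\mapsto-z$, whose boundary is a smooth embedded sphere. We write $\kappa_1,\kappa_2$ for its meridional and azimuthal curvatures.

### 1.2 Previous results

Meyer, Niebel and Seis [1, Theorem 1.1] found a discrete set $\Gamma$ with two properties. For $\gamma\notin\Gamma$ and We sufficiently close to $\gamma$, there is a locally unique near-spherical solution. At each point of $\Gamma$, a local curve of non-spherical solutions with $\mathrm{We}=\gamma$ bifurcates from the spherical vortex.

Gebhard, Niebel and Seis [2] later constructed near-spherical spiralling solutions for small We. Toroidal bubbles are studied in [3, 4]. To my knowledge, all previous rigorous solutions of spherical topology are small perturbations of the sphere. Niebel [5] states as open whether, for $\gamma=0$ and small We, every axisymmetric solution lies on the branch of [1].

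For $\gamma=0$, Miksis, Vanden-Broeck and Keller [6] computed that the bubble flattens until its poles touch. They also reported a maximal Weber number above which there is no steady axisymmetric bubble. Possible nonexistence outside the perturbative regime is also raised in [1, Remark 1.3(6)].

### 1.3 New results

**Theorem 1.** For every $(\mathrm{We},\gamma)\in[0,\infty)^2\setminus\{(0,0)\}$ there is a non-spherical solution of volume $4\pi/3$. If $\mathrm{We}>0$, there are infinitely many.

The parameter range is optimal, since at $(0,0)$ Alexandrov's theorem allows only the ball. In particular, the spherical vortex is non-unique for every $\mathrm{We}=\gamma>0$.

Theorem 1 follows from Theorem 2, applied to all large $N$, and Theorem 3(a). The symbol $\asymp$ means comparable up to absolute constants.

**Theorem 2 (chains).** There is an absolute constant $\varepsilon>0$ with the following property. Let $N\ge2$ be an integer and
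$$0<\mathrm{We}\le\varepsilon N^{1/3},\qquad 0\le\gamma\le\varepsilon N^{5/3}.$$
Then there is a solution $\Omega=\{r<f(z)\}$ of volume $4\pi/3$ with exactly $N$ bulges, of radius $\asymp N^{-1/3}$, and $N-1$ necks, of radius $\asymp\mathrm{We}\,N^{-2/3}$. For fixed $N$ and $(\mathrm{We},\gamma)\to0$, it converges to a row of $N$ equal tangent balls.

**Theorem 3 (global branches).** There are two sets of solutions, each connected in the $C^2$ topology and containing the ball at rest, with the following properties.

**(a) Drops.** On the first set $\mathrm{We}=0$, and $\gamma$ takes every value in $[0,\infty)$. For $\gamma>0$ we have $\kappa_1<\kappa_2$ away from the poles. The ratio of width to length is $\asymp(1+\gamma)^{-3/5}$.

**(b) Bubbles.** On the second set $\gamma=0$. For $\mathrm{We}>0$ we have $\kappa_1>\kappa_2$ away from the poles. The ratio $t$ of the distance between the poles to the equatorial diameter takes every value in $(0,1]$. At volume $4\pi/3$, the Weber number, the diameter and the curvatures are bounded on the whole set.

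Theorem 2 answers the question in [5] negatively and shows that there is no maximal Weber number. Theorem 3(b) shows that the qualitative picture of [6] is correct for the branch issuing from the sphere. No uniqueness or stability is claimed, and the connected sets are not shown to be curves.

Balancing forces across thin necks is a familiar idea from constant mean curvature gluing [9]. Necklaces, double spheres and flux identities appear in Gamow's liquid drop model in [10–12]. Our construction uses quadratures and Schauder's theorem. Theorem 3 follows the strategy of degree theory with a preserved sign condition [13]. Its main new ingredient is Proposition 5.

## 2. Preliminaries

Positive constants $c,C$ may change from line to line.

Orient the profile of $S$ from the north pole to the south pole, with $dr=\cos\phi\,ds$ and $dz=-\sin\phi\,ds$. Then $\kappa_1=d\phi/ds$, $\kappa_2=\sin\phi/r$, and
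$$d(r^2\kappa_2)=Hr\,dr,\qquad d\kappa_2=(\kappa_1-\kappa_2)\,dr/r.\tag{3}$$

Let $-\Delta h=\chi$ with $\chi$ constant. Direct differentiation shows that the form
$$dF_h=r^3\big[(h_z^2-h_r^2+2\chi h)\,dr-2h_rh_z\,dz\big]\tag{4}$$
is closed. We normalise its primitive by $F_h=0$ on the axis. In the exterior case $|\nabla h(X)|=O(|X|^{-4})$, so $F_h$ vanishes on both half-axes and at infinity. Along a curve on which $h=0$,
$$dF_h=|\nabla h|^2r^3\,dr.\tag{5}$$

For $h\in\{v,w\}$, define on $S$
$$G_h=|\nabla h|^2-2F_h/r^4 ,\qquad\text{so that}\quad d(F_h/r^2)=G_h\,r\,dr.$$
By (3) and (5), equation (1) implies
$$\kappa_2=\frac\lambda2+\frac{aF_w-bF_v}{r^2},\tag{6}$$
$$\kappa_1-\kappa_2=r^2(aG_w-bG_v).\tag{7}$$
Conversely, (7) and (3) give (6) for some $\lambda$, and hence (1).

We use two standard consequences of boundary $C^{1,\alpha}$ estimates [14, §8.11]. Here $h\in\{v,w\}$ and $U$ is its domain.

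**(E1)** In a bounded family of uniformly $C^{1,1}$ domains, $h$ is uniformly $C^{1,\alpha}$ up to $S$. By compactness and uniqueness, $\nabla h|_S$ depends continuously on the domain. A $C^{1,1}$ surface satisfying (1) is smooth, by Schauder bootstrapping.

**(E2)** Let $P\in S$ and $0<\delta\le1$. Suppose that, at all points within intrinsic distance $\delta$ of $P$, the curvatures are bounded by $1/\delta$ and $U$ contains a tangent ball of radius $\delta$. Then
$$|\nabla h|\le C\Big(\delta+\delta^{-1}\sup_{U\cap B_\delta(P)}h\Big)$$
on the normal segment of length $c\delta$ from $P$ into $U$. Indeed, the balls cover a one-sided neighbourhood of the local graph of $S$, where the rescaled boundary estimate applies.

## 3. Proof of Theorem 2

We take $\lambda=2$ and rescale at the end. Put $\omega=\mathrm{We}\,N^{-1/3}\le\varepsilon$. We will first choose a large constant $\Lambda$, and then $\varepsilon\le1/(10\Lambda)$. The constants $c,C$ in this section do not depend on $N,\mathrm{We},\gamma,\Lambda,\varepsilon$.

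### 3.1 Trial surfaces

Let $\mathcal X$ be the set of data $(r_0,\dots,r_{2N};p_1,\dots,p_{2N})$ such that:

- $r_0=r_{2N}=0$, and $\omega/\Lambda\le r_k\le\Lambda\omega$ for the other even $k$;
- $|r_k-1|\le\frac1{10}$ for odd $k$;
- $p_k\in C[0,1]$, $|p_k|\le\frac1{10}$ and $\int_0^1p_k=0$;
- $r_{2N-k}=r_k$ and $p_{2N+1-k}=p_k$.

This is a closed bounded convex subset of a Banach space.

Fix $k$ and let $\rho<R$ be the two numbers $r_{k-1},r_k$. On $[\rho,R]$ put
$$\theta(r)=\frac{r^2-\rho^2}{R^2-\rho^2},\qquad \Psi(r)=\frac{r^2+R\rho}{R+\rho}+\int_\rho^rp_k(\theta(s))\,s\,ds .$$
Since $p_k$ has mean zero, the modulus of the integral is at most
$$\tfrac1{20}\min(r^2-\rho^2,R^2-r^2)\le\tfrac1{20}\cdot\tfrac{4R}{R-\rho}(r-\rho)(R-r)\le\tfrac14(r-\rho)(R-r).$$
Also $r-\frac{r^2+R\rho}{R+\rho}=\frac{(r-\rho)(R-r)}{R+\rho}$. Hence $\Psi=r$ at both endpoints, and
$$\Psi\ge\tfrac34r^2,\qquad r-\Psi\ge\tfrac12(r-\rho)(R-r).$$

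Define the $k$-th arc, descending from radius $r_{k-1}$ to radius $r_k$, by $r\sin\phi=\Psi(r)$. Its slope satisfies
$$\tfrac34r\le\Big|\frac{dz}{dr}\Big|=\frac{\Psi}{\sqrt{r^2-\Psi^2}}\le\sqrt{\frac R{(r-\rho)(R-r)}},\tag{8}$$
so its height lies in $[\frac14,4]$. By (3),
$$H=\frac2{r_{k-1}+r_k}+p_k(\theta),\qquad \tfrac34\le\kappa_2\le\frac1r,\qquad-\frac1r\le\kappa_1\le2.\tag{9}$$

Stack the $2N$ arcs symmetrically about $z=0$, and call their endpoints $P_k=(r_k,z_k)$. The tangent is vertical at each interior $P_k$, and the curvatures are bounded on the two polar arcs. We obtain a $C^{1,1}$ domain $\Omega=\{r<f(z)\}$. Its bulges are the $P_k$ with $k$ odd, and its necks are the interior $P_k$ with $k$ even.

By (8), $|\Omega|\asymp N$. Define $a,b$ by (2). Then
$$a\asymp\omega,\qquad 0\le b\le C\varepsilon.\tag{10}$$

### 3.2 Uniform estimates

**Lemma 4.** Every trial surface satisfies:

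1. $r|\nabla v|+r|\nabla w|\le C$ and $|F_v|+|F_w|\le C$ on $S$;
2. $|F_v(P_k)|\le Cr_k^2$ and $F_w(P_k)\ge c$ at every neck.

*Proof.* The maximum principle gives $0\le v,w\le1$. Since $r^{-2}$ is harmonic, it also gives
$$1-w\le(1.1/r)^2\qquad(r\ge1.1).\tag{11}$$

*Gradients.* Along the profile, $\cos\phi=-f'/\sqrt{1+f'^2}$ and $d(\cos\phi)/dz=\kappa_1\le2$. Integrating twice shows that $f$ dominates every tangent semicircle of radius at most $\frac12$ that stays in $\{r>0\}$. So at a point of radius $r$, the domain $\Omega$ contains a tangent ball $B_{r/4}(X_0)$.

The barrier $1-(r/4)^3|X-X_0|^{-3}$ gives $|\nabla w|\le12/r$ at that point. By (9) and (E2), $|\nabla v|\le C/r$ on the inner normal segment of length $cr$.

*Upper bounds for the fluxes.* At a neck, $\Omega$ contains the cylinder $\{r<r_k,\ |z-z_k|<r_k\}$. The preceding bound and interior estimates give $|\nabla v|\le C/r_k$ on the section $z=z_k$. Integrating (4) over this section yields $|F_v(P_k)|\le Cr_k^2$.

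Near a bulge $P_j$, the function $f$ is uniformly $C^{1,1}$ on $|z-z_j|\le\frac15$. By (E2), interior estimates and (11), $|\nabla w|\le Cr^{-3}$ on $\{z=z_j,\ r\ge r_j\}$. Integrating (4) from infinity yields $|F_w(P_j)|\le C$.

By (5), both fluxes vary by at most $C$ along each arc. Each arc joins a bulge to a neck or a pole, so assertion 1 follows.

*The lower bound.* The function $1-w$, extended by $1$ to $\Omega$, is the Newtonian potential in $\mathbb R^5$ of the positive measure $d\nu=|\nabla w|\,d\mathcal H^4|_S$. With $n$ the outer normal, the jump relation for the single layer potential gives
$$\tfrac12|\nabla w|\,n(X)=\frac3{8\pi^2}\ \mathrm{p.v.}\!\int\frac{X-X'}{|X-X'|^5}\,d\nu(X').$$
The truncated integrals are bounded, because $S$ is $C^{1,1}$ and the density is Hölder continuous. Integrate the $z$-component against $\nu$ over $\{z>z_k\}$. The self-interaction cancels by antisymmetry, and (5) gives
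$$F_w(P_k)=\frac3{8\pi^4}\iint_{z>z_k>z'}\frac{z-z'}{|X-X'|^5}\,d\nu(X)\,d\nu(X').$$

The integrand is positive. By (11), Harnack's inequality and Hopf's lemma, $|\nabla w|\ge c$ on the two bands $S\cap\{|z-z_{k\pm1}|\le\frac1{10}\}$. Between these bands $z-z'\ge c$ and $|X-X'|\le C$, so they alone contribute at least $c$. ∎

### 3.3 The fixed point

On $S$ put
$$g=ar^2|\nabla w|^2-br^2|\nabla v|^2,\qquad F=aF_w-bF_v,$$
so that $dF=g\,r\,dr$. Let $g_k(\theta)$ be the restriction of $g$ to the $k$-th arc, and let $\bar g_k=\int_0^1g_k$. Define new data by
$$\hat p_k=g_k-\bar g_k,\qquad \hat r_k=\tfrac12\Big(1-(-1)^k\sqrt{1-4F(P_k)}\Big).$$

By Lemma 4 and (10), $|g|+|F|\le C\varepsilon$. At a neck,
$$c_1\omega\le aF_w\le C_1\omega,\qquad b|F_v|\le C\varepsilon\Lambda^2\omega^2,$$
with absolute constants $c_1\le C_1$. Choose $\Lambda=\max(2/c_1,4C_1)$, and then choose $\varepsilon$ small. At a neck we get $c_1\omega/2\le F\le2C_1\omega$, and therefore
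$$\hat r_k\in[F,2F]\subset[\omega/\Lambda,\Lambda\omega].$$
The other conditions defining $\mathcal X$ follow from $|g|+|F|\le C\varepsilon$, from $F=0$ at both poles, and from symmetry. So the map sends $\mathcal X$ into itself.

For fixed $N$ and $\omega$, the trial domains are uniformly $C^{1,1}$. By (8) and dominated convergence, their arcs are equicontinuous in $\theta$ and depend continuously on the data. By (E1) and Arzelà–Ascoli, the map is continuous and has precompact image. Schauder's theorem gives a fixed point.

At the fixed point, $r_k-r_k^2=F(P_k)$ for $0\le k\le2N$. Since
$$F(P_k)-F(P_{k-1})=\tfrac12(r_k^2-r_{k-1}^2)\,\bar g_k,$$
we obtain $2/(r_{k-1}+r_k)=2+\bar g_k$. Now (9) gives $H=2+g$, which is (1). The surface is smooth by (E1).

Dividing lengths by $R_\Omega\asymp N^{1/3}$ gives the stated sizes. If $N$ is fixed and $(\mathrm{We},\gamma)\to0$, then $g,F\to0$, so before rescaling each arc tends to a unit quarter circle. ∎

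## 4. An inequality on round domains

**Proposition 5.** Let $B\subset\mathbb R^5$ be a ball centred on the axis, and let $U=B$ or $U=\mathbb R^5\setminus\overline B$. Let $h\ge0$ be $O(4)$-invariant and smooth on $\overline U$, with $-\Delta h=\chi\ge0$ constant. In the exterior case assume $\chi=0$ and $h(\infty)=1$. If $h$ vanishes at $P=(r_0,z_0)\in\partial B$ with $r_0>0$, then
$$F_h(P)\le\tfrac{11}{24}\,r_0^4\,|\nabla h(P)|^2 .$$

What matters below is that $\frac{11}{24}<\frac12$.

*Proof.* We may assume that $B$ is the unit ball and $z_0\ge0$. The boundary values of $h$ vanish to second order on the parallel through $P$. Cutting them off near this parallel changes $h$ arbitrarily little in $C^{1,\alpha}$. So we may assume that they vanish near it.

Write $h=h_0+h_1+h_2$. Here $h_0=\chi(1-|X|^2)/10$ in the interior case and $h_0=1-|X|^{-3}$ in the exterior case. The functions $h_1,h_2\ge0$ are harmonic, and decay at infinity in the exterior case. They carry the boundary values above and below the parallel, respectively.

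Put $\tau_i=|\nabla h_i(P)|$, so that $\tau:=|\nabla h(P)|=\tau_0+\tau_1+\tau_2$. We have
$$F_h=F_{h_0+h_1}+F_{h_0+h_2}-F_{h_0}+2Q,\qquad 2Q:=F_{h_1+h_2}-F_{h_1}-F_{h_2}.$$

**Step 1: expansions.** Write $W=(x,\eta)\in\mathbb R^4\times\mathbb R$ and $J=2/|W+e_z|^2$. The inversion $\iota(W)=-e_z+J\,(W+e_z)$ exchanges $U$ with one of the half-spaces $\{\pm\eta>0\}$. The boundary sphere $|x|=\xi$ corresponds to the parallel
$$r=\frac{2\xi}{1+\xi^2},\qquad z=\frac{1-\xi^2}{1+\xi^2}.$$
Let $\xi_0$ correspond to $P$.

The Kelvin transforms $\tilde h_i=J^{3/2}h_i\circ\iota$, $i=1,2$, are Poisson integrals in the half-space. Off the support of its boundary values, the inner normal derivative of $\tilde h_i$ is
$$s_i(x)=c\int|x-x'|^{-5}\,\tilde h_i(x',0)\,dx'.$$

For $|x|=\xi<\rho$, the mean of $|x-x'|^{-5}$ over $|x'|=\rho$ is $\sum_{n\ge0}k_n\xi^{2n}\rho^{-5-2n}$, with $k_0=1$. Equating the Laplacians in $x$ and $x'$ gives
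$$0<\frac{k_{n+1}}{k_n}=\frac{(2n+3)(2n+5)}{(2n+2)(2n+4)}<2 .$$
Consequently, on neighbourhoods of $\{\xi\ge\xi_0\}$ and $\{\xi\le\xi_0\}$ respectively,
$$s_1=\sum_{m\ge0}\alpha_m\xi^{-5-2m},\qquad s_2=\sum_{n\ge0}\beta_n\xi^{2n},\qquad \alpha_m,\beta_n\ge0,\quad \xi_0^2\beta_{n+1}\le2\beta_n.\tag{12}$$

In particular, $|\nabla h_2|=J^{-5/2}s_2$ is nondecreasing along the meridian from the north pole to $P$. By (5),
$$F_{h_0+h_2}(P)\le\tfrac14r_0^4(\tau_0+\tau_2)^2.$$
By reflection, the same bound holds with index $1$. Since $F_{h_0}(P)=\frac14r_0^4\tau_0^2$, we get
$$F_h(P)\le\tfrac14r_0^4(\tau^2-2\tau_1\tau_2)+2Q(P).\tag{13}$$

**Step 2: the cross term.** Regard $Q|_{\partial B}$ as a function of $\xi$ near $\xi_0$. By (5), $Q'(\xi)=\frac12s_1s_2\,\xi^3(1-\xi^2)$. Hence, with $d=n-m$,
$$Q=Q_0+\frac12\sum_{m,n}\alpha_m\beta_n\Big(\frac{\xi^{2d-1}}{2d-1}-\frac{\xi^{2d+1}}{2d+1}\Big)\tag{14}$$
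for some constant $Q_0$. We claim that
$$|Q_0|\le\tfrac53\sum_n\alpha_n\beta_n.\tag{15}$$

Integrate (4) over the horizontal section of $U$ through the parallel, and integrate by parts in $r$. With $q=\partial_zh_1$,
$$\pm Q=\int(\partial_zh_1\partial_zh_2-\partial_rh_1\partial_rh_2)\,r^3dr=\int(q\,\partial_zh_2-h_2\,\partial_zq)\,r^3dr .$$
This is the flux of the divergence-free field $q\nabla h_2-h_2\nabla q$, divided by $|\mathbb S^3|$. Such fluxes are invariant under the Kelvin transform. In the exterior case the singularity at $W=-e_z$ is removable, since $q$ and $h_2$ decay at infinity. We may therefore compute $\pm Q$ from $\tilde q$ and $\tilde h_2$ on the hemisphere $|W|=\xi$.

With $\mathcal E=W\cdot\nabla+\frac32$, the chain rule gives
$$\tilde q=-\tfrac12\partial_\eta\tilde h_1-\mathcal E\tilde h_1+\big(\tfrac12|W|^2\partial_\eta-\eta\,\mathcal E\big)\tilde h_1.$$
The three operators shift the degree of homogeneity by $j=-1,0,1$.

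Let $Y_n$ be the $O(4)$-invariant homogeneous harmonic polynomial of degree $2n+1$ that is odd in $\eta$ and has inner normal derivative $|x|^{2n}$. By odd reflection and (12),
$$\tilde h_1=\sum\alpha_m|W|^{-4m-5}Y_m,\qquad \tilde h_2=\sum\beta_nY_n,$$
and both series converge geometrically near $|W|=\xi_0$.

The term $(m,n,j)$ contributes a multiple of $\xi^{2(n-m)+j}$ to the flux. So the constant term of the Laurent series comes only from $j=0$ and $m=n$. For these terms $-\mathcal E$ acts as multiplication by $(4n+5)/2$, and the two degrees differ by $4n+5$. Thus
$$Q_0=\pm\sum_nB_n\alpha_n\beta_n,\qquad B_n=\tfrac12(4n+5)^2\int_0^1Y_n^2\,(1-\eta^2)\,d\eta,$$
where $Y_n$ is restricted to $|W|=1$.

On that sphere $Y_n=\pm C_{2n+1}(\eta)/C_{2n+1}'(0)$, where $C_l=C_l^{(3/2)}$ is the Gegenbauer polynomial. The classical formulas
$$\int_0^1C_l^2(1-\eta^2)\,d\eta=\frac{(l+1)(l+2)}{2l+3},\qquad|C_{2n+1}'(0)|=\frac{3\,(5/2)_n}{n!}$$
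give $B_0=\frac53$ and
$$\frac{B_{n+1}}{B_n}=\frac{(4n+9)(2n+2)(2n+4)}{(4n+5)(2n+3)(2n+5)}.$$
The denominator exceeds the numerator by $3$. Hence $B_n\le\frac53$, which proves (15).

**Step 3: summation.** Put $c_d=\xi_0^{2d}\sum_{n-m=d}\alpha_m\beta_n\ge0$. By (12),
$$c_1\le2c_0,\qquad \sum_{d\in\mathbb Z}c_d=\xi_0^5s_1s_2=r_0^5\tau_1\tau_2 .$$
Since $r_0/\xi_0=1+z_0$ and $r_0\xi_0=1-z_0$, formulas (14) and (15) give
$$r_0Q(P)\le\tfrac53r_0c_0+\sum_d\frac{1+2dz_0}{4d^2-1}\,c_d .$$
For $d\ne0,1$, the coefficient of $c_d$ is at most $\frac13$. Therefore
$$r_0Q(P)-\tfrac23\sum_dc_d\le\tfrac53(r_0-1)c_0+\tfrac13(2z_0-1)c_1 .$$
If $z_0\le\frac12$, the right side is nonpositive. Otherwise it is at most $\frac13(5r_0+4z_0-7)c_0$, which is nonpositive because $5r_0+4z_0\le\sqrt{41}<7$.

Hence $Q(P)\le\frac23r_0^4\tau_1\tau_2$. Inserting this in (13) and using $\tau_1\tau_2\le\tau^2/4$,
$$F_h(P)\le r_0^4\big(\tfrac14\tau^2+\tfrac56\tau_1\tau_2\big)\le\tfrac{11}{24}r_0^4\tau^2.\qquad∎$$

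## 5. Proof of Theorem 3

We treat both cases together. For drops, $a=0$ and $(h,\mu)=(v,b)$. For bubbles, $b=0$ and $(h,\mu)=(w,a)$. Write $U$ for the domain of $h$, and put $F=F_h$, $G=G_h$ and $\tau=|\nabla h|$ on $S$.

### 5.1 Continuation

Let $\mathcal O$ be the set of even $y\in C^2[-1,1]$ with $y(\pm1)=0$, $y>0$ on $(-1,1)$ and $y'(1)<0$. Put
$$D_y=\{r^2<y(z)\},\qquad \ell=\sqrt{y+y'^2/4},\qquad e=1+y''/2 .$$
On $\partial D_y$ one computes $\kappa_2=1/\ell$ and $\kappa_2-\kappa_1=ye/\ell^3$.

For drops, take $U=\Omega=D_y$. For bubbles, let $U$ be the image of $D_y\setminus\{0\}$ under $X\mapsto X/|X|^2$.

Up to orientation, $r(\kappa_1-\kappa_2)$ is the geodesic curvature of the profile in the hyperbolic metric $(dr^2+dz^2)/r^2$. The inversion is an isometry of this metric, and it maps the interior of $\partial D_y$ to the exterior of $S$. Hence (7) becomes
$$e=\mu\,\mathcal N(y),\qquad \mathcal N(y)=\begin{cases}\ell^3G&\text{for drops},\\ \ell^3(y+z^2)^{-3}G&\text{for bubbles},\end{cases}\tag{16}$$
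with $G$ evaluated at the corresponding point of $S$.

The sets $\mathcal O_m=\{y\in\mathcal O:\|y\|_{C^2}\le m,\ \ell\ge1/m\}$ are closed and their interiors exhaust $\mathcal O$. Each of them yields uniformly $C^{1,1}$ domains. Near a pole, (5) gives
$$G(r)=\tau^2(r)-2\int_0^1\tau^2(sr)s^3\,ds.$$
So by (E1), the map $\mathcal N:\mathcal O\to C[-1,1]$ is continuous and is compact on each $\mathcal O_m$. Integrating twice, (16) takes the form $y=1-z^2+\mu\mathcal K(y)$, where $\mathcal K$ is continuous and compact from each $\mathcal O_m$ into $C^2$.

Let $\mathcal C$ be the component of $(0,1-z^2)$ in the set of solutions in $[0,\infty)\times\mathcal O$. The Leray–Schauder continuation argument [13] shows that
$$\mathcal C\not\subset[0,m]\times\mathcal O_m\quad\text{for every }m.\tag{17}$$
Indeed, otherwise $\mathcal C$ is compact. It then has an open neighbourhood, contained in some $[0,m']\times\mathcal O_{m'}$, with no solutions on its relative boundary. The degree on the $\mu$-slices of this neighbourhood is constant. But it equals $1$ at $\mu=0$ and $0$ for large $\mu$.

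### 5.2 A preserved sign

Suppose that $e\ge0$. Then $y+z^2$ is convex, so it lies above its tangent line at any $z_0$. This says
$$y(z)\ge\ell(z_0)^2-\big(z-z_0-\tfrac12y'(z_0)\big)^2 .$$
Since $y(\pm1)=0$, the domain $D_y$ contains the ball of radius $\ell(z_0)$ that is centred on the axis and tangent to $\partial D_y$ at height $z_0$. Moreover, $D_y$ is the union of these balls.

It follows that for every $P\in S$, the domain $U$ contains a *round domain* $U_P$ tangent along the parallel through $P$. It is a ball, the exterior of a ball, or a half-space. Its boundary has radius $1/|\kappa_2(P)|$.

**Lemma 6.** On $\mathcal C$ we have $G\ge\tau^2/12>0$ everywhere on $S$.

*Proof.* Let $\mathcal C^+$ be the subset of $\mathcal C$ where $G>0$ on $S$. It is open. It contains the sphere, on which $G=\tau^2/2$.

Take an element of $\mathcal C^+$ with $\mu>0$. Then $e>0$ by (16). Apply Proposition 5 to $h$ on $U_P$. This gives $G\ge\tau^2/12$ at every non-polar point with $\kappa_2\neq0$. By (3) and (7), the non-polar zeros of $\kappa_2$ are isolated. So the inequality holds on all of $S$ by continuity.

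The inequality passes to limits by (E1), and $\tau>0$ by Hopf's lemma. Hence $\mathcal C^+$ is also closed, and $\mathcal C^+=\mathcal C$. ∎

Together with (7), this proves the curvature inequalities in Theorem 3.

Let $K$ be the complement of the meridian section of $U$ in the half-plane $\{r>0\}$. It is an intersection of hyperbolic half-planes, so it is hyperbolically convex. It contains a geodesic ray from each non-polar $P\in S$, namely the outward horizontal ray from $\partial D_y$ or its image under the inversion.

### 5.3 A priori bounds

In this subsection we rescale each solution so that $\max_Sr=1$. All symbols denote the rescaled quantities. In particular, $0\le h\le1$.

For bubbles, convexity of $y+z^2$ shows that $\Omega$ lies in the unit ball. Also, $\Omega$ contains the flat disc $\{z=0,\ r<1\}$. We call $P_*=(1,0)$ the equator.

**Lemma 7.** The quantities $\mu,|\lambda|,|\kappa_1|,|\kappa_2|,\tau,G$ are uniformly bounded on $\mathcal C$.

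*Proof.* We may assume $\mu>0$.

**Step 1: bounds for $\mu$ and $\lambda$.**

*Drops.* At a point with $r=1$ we have $\kappa_2=1$ and $0\le\kappa_1\le1$. By (7) and Lemma 6, $b\tau^2\le12$ there. Comparison with the inscribed unit ball gives $\tau\ge\frac15$. Hence $b\le300$ and $1\le\lambda\le14$.

*Bubbles.* By symmetry and the Cauchy–Schwarz inequality,
$$F(P_*)=\int_1^\infty w_r(r,0)^2\,r^3dr\ge2.\tag{18}$$
Follow the profile upwards from $P_*$. At first $r$ decreases, and by (3) so does $\kappa_2$. At a first further point $P=(r_P,z_P)$ with vertical tangent, we must therefore have $\kappa_2=-1/r_P$. Then $U_P$ is the ball of radius $r_P$ centred at $(0,z_P)$. It misses the origin, so $|z_P|\ge r_P$. Since $|P|\le1$, this forces $r_P\le1/\sqrt2$.

Thus $r$ decreases strictly at least until $r=\frac34$. On this arc, Lemma 6 and (5) give $r\,dF/dr\ge\frac{24}{11}F$, so $F\le F(P_*)r^{24/11}$. By (6), $\lambda=2-2aF(P_*)$, and at $r=\frac34$
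$$-\tfrac43\le\kappa_2\le1-aF(P_*)\big(1-(3/4)^{2/11}\big).$$
Therefore
$$aF(P_*)\le C.\tag{19}$$
This bounds $\lambda$ and, by (18), also $a$.

**Step 2: gradient estimates.** Put $M=\max_S\max(|\kappa_1|,|\kappa_2|)\ge1$ and $\delta=1/M$. Each $U_P$ contains a ball of radius $\delta$ tangent at $P$, so (E2) applies everywhere. With the maximum principle, it gives $|\nabla h|\le CM$ in $U$.

Integrate (4) from the axis to $P$ along the shorter meridian arc of $\partial U_P$. This arc has length at most $\pi r_P/2$, and $r\le r_P$ on it. We obtain
$$\tau\le CM,\qquad|F|\le CM^2r^4\quad\text{on }S.\tag{20}$$
So it remains to bound $M$.

Fix a non-polar $P\in S$. With $Z=r+iz$, use the conformal coordinate $\zeta=(Z-P)/(Z+\bar P)$. It maps the half-plane to the unit disc, and geodesics through $P$ to diameters. Suppose that, after a rotation of $\zeta$,
$$K\supset\{|\zeta|\le\varrho,\ |\arg\zeta|\ge\pi/(2\beta)\},\qquad \tfrac12\le\beta\le\tfrac34,\quad0<\varrho\le\tfrac12.\tag{21}$$
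Because $K$ contains a ray from $P$, this always holds with $\beta=\varrho=\frac12$. We claim that (21) implies
$$r_P^2\tau(P)^2\le C_{\beta,\varrho}\big(1+(r_PM)^{2-2\beta}\big).\tag{22}$$

If $r_P\le10\delta$, this follows from (20). Otherwise put $u=(r/r_P)^{3/2}h$. Since
$$(\partial_r^2+\partial_z^2)(r^{3/2}h)=r^{3/2}\big(\tfrac34r^{-2}h-\chi\big),\qquad\chi\in\{0,1\},$$
we have $0\le u\le C$ and $\Delta_\zeta u\ge-C$ in $\{|\zeta|<\frac12\}\setminus K$. Here $\Delta_\zeta$ is the planar Laplacian.

For $L=L(\beta)$ large, the function
$$\Phi=L\operatorname{Re}\zeta^\beta-\operatorname{Re}\zeta-|\zeta|^2/4$$
satisfies $\Delta_\zeta\Phi=-1$ and $\Phi\ge|\zeta|/8$ on $\{|\zeta|\le1,\ |\arg\zeta|\le\pi/(2\beta)\}$. The lower bound uses that $-\operatorname{Re}\zeta\ge|\zeta|/2$ on the two sides of this sector.

The maximum principle gives $u\le C_{\beta,\varrho}|\zeta|^\beta$. So $h\le C_{\beta,\varrho}(\delta/r_P)^\beta$ on $U\cap B_\delta(P)$, and (E2) yields (22).

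**Step 3: the bound for $M$.** Suppose that $M\to\infty$ along a sequence. We first show that
$$\max_S\mu r^2\tau^2=o(M).\tag{23}$$
If not, pass to a subsequence with points $P$ at which $\mu r_P^2\tau^2\ge cM$. By (22) with $\beta=\frac12$ and Step 1, both $\mu$ and $r_P$ are bounded below.

We claim that $K$ then contains a hyperbolic disc of fixed radius at bounded distance from $P$. For drops this is clear, because $K\supset\{r\ge1\}$.

For bubbles, (19) now bounds $F(P_*)$. Suppose that $\max_S|z|\to0$ along a subsequence. By the maximum principle, $w$ converges to the corresponding function $w_*$ for the flat unit disc. The classical formula in oblate spheroidal coordinates gives
$$w_*(r,0)=c\int_0^{\sqrt{r^2-1}}\frac{ds}{(1+s^2)^2},\qquad\partial_rw_*(r,0)=\frac c{r^3\sqrt{r^2-1}}.$$
Fatou's lemma and (18) then give $F(P_*)\to\infty$, a contradiction.

So $K$ contains a point of the unit half-disc with $z\ge c$. By convexity, it contains the geodesic triangle spanned by this point, $(\frac12,0)$ and $P_*$. These triangles lie in a compact nondegenerate family, if ideal vertices are allowed. This proves the claim.

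The convex hull of $P$ and the disc lies in $K$. Hence (21) holds with fixed $\beta>\frac12$ and fixed $\varrho$. Now (22) contradicts the choice of $P$, and (23) is proved.

By (1), (23) and Step 1, $H=o(M)$ uniformly on $S$. Hence eventually $\max|\kappa_2|\ge M/2$. This maximum is not attained at a pole, where $\kappa_2=\lambda/2$. By (3) and $\kappa_1\ne\kappa_2$, it is attained where the tangent is vertical. At that point $r=1/|\kappa_2|\le2/M$, so (20) gives $|F|\le Cr^2$. Then (6) gives $|\kappa_2|\le C$, a contradiction. ∎

### 5.4 Conclusion

**Drops.** Return to the scale $\Omega=D_y$ and put $R=\max\sqrt y$. Since $y+z^2$ is convex, $R\le1$. Lemma 7, equation (16) and the inscribed balls give
$$cR\le\ell\le R,\qquad 0\le e\le CbR^5\le C.$$
Moreover,
$$1-R^2\le1-y(0)=\int_0^12(1-z)e\,dz\le CbR^5.$$
It follows that $R\asymp(1+b)^{-1/5}$. If $b$ were bounded on $\mathcal C$, these estimates would contradict (17). So $b$ is unbounded.

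The inscribed balls have radii at least $cR$, and their centres fill the interval $|z|\le1-\ell(1)$. Thus $|\Omega|\asymp R^2$. By (2),
$$\gamma\asymp bR^{10/3}\asymp b(1+b)^{-2/3}.$$
Hence $\gamma$ is unbounded, and by connectedness it takes every value in $[0,\infty)$. The same relation gives $R\asymp(1+\gamma)^{-3/5}$. This proves (a).

**Bubbles.** In the scale of §5.1 the poles are at $z=\pm1$ and the equatorial radius is $y(0)^{-1/2}$. So $t=\sqrt{y(0)}\le1$.

Suppose that $t\ge t_0>0$ on $\mathcal C$. Then $t_0^2\le y+z^2\le1$. The rescaling of §5.3 and the inversion therefore have uniformly bounded derivatives near $S$, as do their inverses. By Lemma 7, the quantities $a$, $G$ and $1/\ell$ are bounded. Since $\ell\le1$, equation (16) bounds $y''$. This contradicts (17). Hence $\inf t=0$, and by connectedness $t$ takes every value in $(0,1]$.

Finally, normalise the equatorial radius to $1$. The tangent at $P_*$ is vertical and the curvature is bounded, so the profile reaches a height $z\ge c$. The triangle from Step 3 then gives $c\le R_\Omega\le1$. By Lemma 7, $\mathrm{We}=8aR_\Omega$ is bounded, and so are the diameter and the curvatures after rescaling to volume $4\pi/3$. This proves (b). ∎
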